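\documentclass{amsart}
\usepackage{amssymb,amsmath}

\def\OO{{\mathcal O}}
\def\CC{{\mathcal C}}
\def\CD{{\mathcal D}}
\def\CI{{\mathcal I}}
\def\CJ{{\mathcal J}}
\def\CL{{\mathcal L}}
\def\CP{{\mathcal P}}
\def\CU{{\mathcal U}}
\def\CX{{\mathcal X}}
\def\CY{{\mathcal Y}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\<{\langle}
\def\>{\rangle}
\newcommand{\an}{\mathrm{an}}
\newcommand{\et}{\text{\rm\'et}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Star}{\operatorname{Star}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Rational Homotopy and Dual Complexes]{Rational Homotopy and the Dual Complexes of Projective Degenerations}
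\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the homotopy types of dual complexes of projective semistable degenerations, in any residue characteristic. We show that every map to such a complex whose homotopy fiber is connected and has finite homotopy groups is realized, in any given range of degrees, by a morphism of smooth projective varieties. It follows that for a simply connected finite complex, the property of being a dual complex in all large dimensions, up to top-dimensional spheres, depends only on the rational homotopy type. We also show that, up to such spheres, every simply connected finite $3$-complex comes from a degeneration of threefolds, and every finite complex occurs after enough suspensions.
\end{abstract}

\maketitle

\section{Introduction}

Fix a complete discrete valuation ring $\OO$ whose residue field $k$ is algebraically closed, and write $K$ for its fraction field. A semistable model of a smooth projective variety $X$ over $K$ has a dual complex $\Gamma_X$, which records how the components of the special fiber meet. This complex is a deformation retract of the Berkovich space $X^{\an}$ \cite{B2}. When $X$ compactifies a sch\"on subvariety of a torus, it has the homotopy type of the space by which Helm and Katz \cite{HK} parameterize the tropical variety. Which homotopy types arise in this way?

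Following work of Hacking \cite{Ha}, Helm and Katz obtained restrictions by identifying $H^*(\Gamma_X,\QQ_l)$ with the weight zero part of the cohomology of $X$; see also \cite{B3}. Cartwright \cite{Ca} showed that a closed surface of negative Euler characteristic is not the dual complex of a degeneration of surfaces. The identification with weight zero cohomology says nothing about torsion, Steenrod operations or attaching maps of finite order. These are sometimes severely restricted: in residue characteristic zero, $\Gamma_X$ is contractible if $X$ is rationally connected \cite{dFKX}, a result recently extended by Burke \cite{Bu}. On the other hand, Payne \cite{Pay} showed that the Lefschetz theorem for $X^{\an}$ fails with integer coefficients.

We show that for simply connected complexes, and varieties of unrestricted type, all obstructions are rational. Our main result, Theorem~\ref{thm:main}, starts from any map $f:\Delta\to\Gamma_X$ whose homotopy fiber is connected and has finite homotopy groups. For every $n$ it produces a smooth projective variety $X'$ of dimension $n$, with a semistable model and a morphism $X'\to X$, such that the induced map on dual complexes factors up to homotopy as
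$$\Gamma_{X'}\longrightarrow\Delta\stackrel{f}{\longrightarrow}\Gamma_X,$$
with the first arrow $n$-connected. There is no hypothesis on the fundamental group of $\Gamma_X$, or on the characteristics of $K$ and $k$. If $\Delta$ is a simply connected finite complex of dimension at most $n$, the conclusion implies that
\begin{equation}\label{eq:wedge}
\Gamma_{X'}\simeq\Delta\vee S^n\vee\dots\vee S^n.
\end{equation}

From this we deduce Theorem~\ref{thm:criterion}. A simply connected finite complex $\Delta$ satisfies \eqref{eq:wedge} for all large $n$ if and only if it is formal and its rational cohomology ring agrees, in arbitrarily large ranges, with those of simply connected dual complexes. The realization problem for these homotopy types is therefore equivalent to a problem about weight zero cohomology rings. When rational products play no role, that problem is easily solved. By Corollary~\ref{cor:stable}, every simply connected finite $3$-complex satisfies \eqref{eq:wedge} with $n=3$, and a sufficiently high suspension of any finite complex satisfies it with $n$ equal to its dimension.

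The proof has three ingredients. The first, Proposition~\ref{prop:lefschetz}, is a Lefschetz theorem: a closed union of strata in a degeneration has the same dual complex, in a range, as a smooth complete intersection, provided that it is cut out by few equations. We use it to prescribe the fixed sets of a finite group acting on a dual complex while keeping the action on the variety free. The second, Proposition~\ref{prop:trivialize}, is that a fibration over $\Gamma_X$ with finite homotopy becomes trivial on a Galois alteration of $X$. The third, Proposition~\ref{prop:cover}, is combinatorial. It shows that the total space of the fibration is then, in a range, a finite quotient of a complex with the homotopy type of the alteration.

Several of these ideas have precedents. Free quotients of complete intersections were used by Serre \cite{Ser} to realize finite fundamental groups. Killing torsion classes by finite covers goes back to Artin \cite{Ar}; see also Bhatt \cite{Bh}. Our combinatorial construction is a finite form of Segal's unraveling \cite{Seg}, and was suggested by Ellis's description \cite{El} of spaces with finite homotopy in terms of simplicial finite groups. The closest realization theorems are those of Kapovich and Koll\'ar \cite{KK} and Koll\'ar \cite{Ko}. Koll\'ar shows that every finite complex is the dual complex of a simple normal crossings variety, and that up to homotopy the dual complexes of rational singularities are exactly the rationally acyclic ones. Those normal crossings varieties are not required to admit a projective smoothing, and producing the smoothing is the main difficulty here.

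We do not determine which rational cohomology rings occur, and we do not control the number of spheres in \eqref{eq:wedge}.

\section{Toroidal Models}

We first collect the facts about models that we need. We replace $K$ by a finite extension whenever convenient, and write $\pi$ for a uniformizer. Analytifications are taken over the completed algebraic closure of $K$. A map is {\em $n$-connected} if it is bijective on $\pi_i$ for $i<n$ and surjective on $\pi_n$. A map from a complex of dimension at most $n$ lifts, up to homotopy, along any $n$-connected map.

\begin{defn}
A {\em toroidal model} is a flat projective $\OO$-scheme $\CX$ with geometrically connected generic fiber $X$, such that
\begin{itemize}
\item \'etale locally, $\CX$ is smooth over the affine toric $\OO$-scheme attached to a bounded integral polytope, and
\item the components of the special fiber are normal.
\end{itemize}
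It is {\em semistable} if it is regular, that is, if the polytopes are unimodular simplices.
\end{defn}

The generic fiber of a toroidal model is smooth. We use the following standard properties \cite{KKMS,Ka}.
\begin{itemize}
\item The polytopes glue to a finite polyhedral complex $\Gamma_\CX$. Its open cells $\tau$ correspond to the strata of the special fiber. The stratum of $\tau$ is smooth and connected, of dimension $\dim X-\dim\tau$. Valuations of monomials define a map $X^{\an}\to\Gamma_\CX$. Products of models give products of complexes.
\item A monomial ideal $\CI$ containing a power of $\pi$ defines a function on $\Gamma_\CX$, the minimum of the valuations of its generators. It is nonnegative, and concave and piecewise linear on each cell. After a finite extension, the normalized blowup of $\CI$ is toroidal, and its complex is the subdivision into domains of linearity of this function.
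\item After a finite extension, the barycentric subdivision of $\Gamma_\CX$ is the complex of a toroidal model of $X$, and some subdivision is the complex of a semistable model of $X$.
\end{itemize}

We say that $X$ is {\em semistable} if it has a toroidal model, and hence a semistable one, after a finite extension. In residue characteristic zero this holds for all smooth projective varieties \cite{KKMS}.

\begin{thm}[\cite{B2}, Theorems 5.2 and 5.4]\label{thm:berkovich}
If $\CX$ is semistable, then $\Gamma_\CX$ embeds in $X^{\an}$ as a set of valuations on the function field, and there is a strong deformation retraction $(x,t)\mapsto x_t$ of $X^{\an}$ onto it. The deformation commutes with automorphisms of $\CX$, and $|h(x)|\le|h(x_t)|$ for $h$ regular near the reduction of $x$.
\end{thm}

The last property shows that the deformation preserves $U^{\an}$ for each dense open $U\subset X$. We write $\Gamma_X$ for the complex of any toroidal model. Up to homotopy it is functorial in $X$.

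Two auxiliary models will be used repeatedly. Let $\CD$ be the blowup of $\PP^1_\OO$ at two closed points. Its complex is the interval $[-1,1]$, with vertices $-1,0,1$. For a finite group $G$, let $C$ be a smooth projective curve over $\OO$, with connected fibers, on which $G$ acts freely. Such a curve exists over $k$ by Serre's construction \cite{Ser}, and one lifts the quotient curve together with its \'etale cover.

Call an action of $G$ on a polyhedral complex {\em admissible} if no two distinct vertices of a cell lie in the same orbit. Every action becomes admissible after barycentric subdivision, and a diagonal product of admissible actions is admissible.

\begin{lemma}\label{lemma:quotient}
Let $G$ act on a toroidal model $\CY$. If $G$ acts freely on $\CY$ and admissibly on $\Gamma_\CY$, then $\CY/G$ is toroidal with complex $\Gamma_\CY/G$. For any action, $\Gamma_\CY/G$ is homeomorphic to the complex of a toroidal model.
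\end{lemma}
\begin{proof}
In the first case $\CY\to\CY/G$ is \'etale, so the quotient has the same charts. Distinct translates of a component of the special fiber are disjoint, so the components downstairs are normal. The strata downstairs correspond to orbits of strata upstairs. In general, subdivide barycentrically and multiply by $C$, whose complex is a point.
\end{proof}

\section{Complete Intersections}

A general complete intersection in a toroidal model has as its complex a skeleton of the ambient one, with the top cells repeated. We need a version in which the ambient complex is replaced by an open subset. The idea is to contract the unwanted part of the special fiber to a set of small dimension.

\begin{prop}\label{prop:lefschetz}
Let $\CP$ be a toroidal model of relative dimension $d$, and $\CI$ a monomial ideal containing $\pi$. Let $W\subset\Gamma_\CP$ be the union of the open cells whose strata lie in the zero locus of $\CI$. Suppose that $\CI$ is generated by $\pi$ and sections $s_1,\dots,s_c$ of an ample line bundle $\CL$. If $1\le n\le d-c$, there are a toroidal model $\CX$ of relative dimension $n$ and a morphism $\CX\to\CP$ inducing an $n$-connected map $\Gamma_\CX\to W$.
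\end{prop}
\begin{proof}
Let $\varphi$ be the function attached to $\CI$, normalized so that $\pi$ has valuation $1$. Then $W=\{\varphi>0\}$. Choose a rational number $\delta\in(0,1)$ smaller than the value of $\varphi$ at the barycenter of each cell of $W$, and put
$$\Omega=\{\varphi\ge\delta\}.$$
Let $\Theta$ be the subcomplex of the barycentric subdivision spanned by these barycenters. By concavity, $\Theta\subset\Omega$. The usual straight-line deformation retraction of $W$ onto $\Theta$ moves each point along a segment in its own cell, so by concavity again it preserves $\Omega$. Thus $\Omega\to W$ is a homotopy equivalence.

Extend $K$ so that it contains $\pi^\delta$, keeping the meaning of $\pi$. Let $\CP'$ be the normalized blowup of
$$\CJ=\CI+(\pi^\delta)=(s_1,\dots,s_c,\pi^\delta),$$
over an extension for which it is toroidal. Its complex is the subdivision defined by $\min(\varphi,\delta)$, and $\Omega$ is a subcomplex. Let $\CU\subset\CP'$ be the open set on which $\pi^\delta$ generates $\CJ\OO_{\CP'}$. It consists of the generic fiber and the strata of the cells of $\Omega$. It is the normalization of a chart of the blowup, so it is affine over $\CP$.

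Choose $r$ with $\CL^r$ very ample, and let $g_0,\dots,g_M$ be a basis of its sections. The sections $s_i^r$ and $\pi^{r\delta}g_j$ generate the line bundle $(\CJ\CL)^r$ on $\CP'$, and so define
$$\psi=(s_1^r:\dots:s_c^r:\pi^{r\delta}g_0:\dots:\pi^{r\delta}g_M):\CP'\longrightarrow\PP^{c+M}_\OO.$$
Let $\Lambda\cong\PP^{c-1}_\OO$ be the locus where the last $M+1$ coordinates vanish. Then $\CU$ is the preimage of the complement of $\Lambda$. Over this complement $\psi$ is proper and affine, hence finite. The Stein factorization of $\psi$ therefore gives a projective $\OO$-scheme $\CP''$ which contains $\CU$ as an open set. The complement $\CP''\setminus\CU$ lies in the special fiber and is finite over $\Lambda_k$, so it has dimension less than $c$.

Embed $\CP''$ in a projective space over $\OO$. Let $\CX$ be its intersection with $d-n$ hypersurfaces of degree $e$ whose reductions are general. Since $d-n\ge c$, we have $\CX\subset\CU$. By Bertini's theorems, $\CX$ meets the stratum of each cell $\tau$ of $\Omega$ transversely, in dimension $n-\dim\tau$. The intersection is irreducible if $\dim\tau<n$, finite and nonempty if $\dim\tau=n$, and empty otherwise. By transversality, $\CX$ is smooth over the toric charts of $\CU$. Its generic fiber is a complete intersection of ample divisors, of positive dimension, so it is geometrically connected.

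Thus $\CX$ is toroidal, and $\Gamma_\CX$ is obtained from the $n$-skeleton of $\Omega$ by replacing each $n$-cell with a positive number of copies. In particular $\Gamma_\CX\to\Omega$ is $n$-connected.
\end{proof}

\begin{rem}\label{rem:spheres}
We allow $c=0$ and $\CI=(\pi)$, in which case $\Omega=\Gamma_\CP$. Each additional copy of an $n$-cell contributes a wedge summand $S^n$. If $n<d$, the number of copies tends to infinity with $e$.
\end{rem}

\section{Finite Quotients}

A group acting freely on a variety may have many fixed points on its dual complex. We now show that these fixed sets can be chosen at will, as long as the underlying nonequivariant homotopy type is unchanged in a range.

\begin{prop}\label{prop:quotient}
Let a finite group $G$ act, not necessarily faithfully, on a semistable model $\CY$. Let $F$ be a finite $\Delta$-complex with embedded closed simplices, on which $G$ acts. Let $h:F\to\Gamma_\CY$ be an equivariant map that is simplicial for the barycentric subdivision of $\Gamma_\CY$, and suppose that $h$ is $(n+1)$-connected, with $n\ge1$.

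Then there are a semistable variety $X'$ of dimension $n$, a morphism $X'\to Y/G$, and an $n$-connected map $\Gamma_{X'}\to F/G$ through which the induced map $\Gamma_{X'}\to\Gamma_\CY/G$ factors up to homotopy.
\end{prop}
\begin{proof}
We begin by thickening $F$ to an open union of cells. Let $\mathbf F$ be the poset of simplices of $F$, so that its order complex $|\mathbf F|$ is the barycentric subdivision of $F$. For $u\in\mathbf F$, let $\sigma(u)$ be the smallest closed cell of $\Gamma_\CY$ containing $h(u)$. The map $\sigma$ is equivariant and preserves order. Let $I$ be the $G$-set of ordered pairs of incomparable elements of $\mathbf F$. The model $\CY\times\CD^I$ has complex
$$A=\Gamma_\CY\times[-1,1]^I.$$
Write $w_{uv}$ for the coordinates on the cube, and put
$$W_u=\Star(\sigma(u))\times\{w: w_{uv}<0<w_{vu}\text{ whenever }(u,v)\in I\},\qquad W_1=\bigcup_u W_u,$$
where $\Star$ denotes the open star. The set $W_1$ is a $G$-stable open union of cells. If $u$ and $v$ are incomparable, then $W_u\cap W_v$ is empty.

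For a chain $\rho$ in $\mathbf F$, define a point $j(\rho)\in A$ as follows. Its first coordinate is the barycenter of $\sigma(\max\rho)$. Its coordinate $w_{uv}$ is $-1$ if $u\in\rho$, is $1$ if $v\in\rho$, and is $0$ otherwise. Then $\bigcap_{u\in\rho}W_u$ is star-shaped about $j(\rho)$. Extend $j$ linearly over the barycentric subdivision of $|\mathbf F|$. This gives an equivariant map $j:F\to W_1$ which carries the closed star of the vertex $u$ into $W_u$. By the nerve theorem, $j$ is a homotopy equivalence.

The same argument applies to the fixed set of a subgroup $H$. Indeed, if $x\in W_1^H$, then $\{u:x\in W_u\}$ is an $H$-stable chain, so $H$ fixes each of its elements. Hence $W_1^H$ is covered by the sets $W_u^H$ with $u\in\mathbf F^H$, and their nonempty intersections are again star-shaped. By the equivariant Whitehead theorem, $j$ is a $G$-homotopy equivalence. Both $h$ and the composite $F\to W_1\to\Gamma_\CY$ carry each simplex $u$ into $\sigma(u)$, so they are equivariantly homotopic along straight lines. In particular, $W_1\to A$ is $(n+1)$-connected.

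Let $\CP_1$ be the product of $C$ with the barycentric subdivision of $\CY\times\CD^I$. By Lemma~\ref{lemma:quotient}, $\CP_1/G$ is toroidal with complex $A/G$. The strata of the cells of $W_1/G$ form a closed set, whose ideal $\CI_1$ is monomial and contains $\pi$. Choose an ample bundle $\CL_1$ on $\CP_1/G$ such that $\CI_1\CL_1$ is generated by sections $s_1,\dots,s_c$. We have no control over $c$, so we shall raise the dimension without adding equations.

Let $\CC$ be the blowup of $C$ at the orbit of a closed point. Its complex $T$ is the cone on the set $G$. The curve $\CC/G$ has one exceptional component $E$. Let $Z$ be a section of $\CC/G$ over $\OO$ that meets $E$. The divisor $2Z+E$ has degree one on both components of the special fiber, so it is ample. Its canonical section $s$ generates, together with $\pi$, the ideal of $E$: near $Z$ that ideal is $(\pi)$, and away from $Z$ it is $(s)$.

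For $m\ge1$ consider the toroidal model
$$\CP=(\CP_1\times\CC^m)/G,\qquad\Gamma_\CP=(A\times T^m)/G.$$
It is finite over $(\CP_1/G)\times(\CC/G)^m$, so the $c$ sections $s_i\boxtimes s\boxtimes\dots\boxtimes s$ pull back to sections of an ample bundle on $\CP$. With $\pi$ they generate the monomial ideal
$$\CI=(\pi)+\CI_1\cdot\OO_\CP(-E_1-\dots-E_m),$$
where $E_i$ is the pullback of $E$ from the $i$th factor. Let $J$ be the complement in $T^m$ of the point all of whose coordinates are the apex of $T$. The open set attached to $\CI$ is
$$W=(W_1\times T^m)/G\ \cup\ (A\times J)/G.$$

The first of these two open sets is homotopy equivalent to $F/G$, since $T$ is equivariantly contractible. Their intersection is $(W_1\times J)/G$. Because $G$ acts freely on $J$, the inclusion
$$(W_1\times J)/G\longrightarrow(A\times J)/G$$
is a map of fiber bundles over $J/G$. It is $(n+1)$-connected on fibers, and therefore $(n+1)$-connected. Homotopy pushouts preserve connectivity of maps, so $F/G\to W$ is $(n+1)$-connected.

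Now take $m\ge n+c$. Proposition~\ref{prop:lefschetz} gives a variety $X'$ of dimension $n$, mapping to the generic fiber of $\CP$ and hence to $Y/G$, with $\Gamma_{X'}\to W$ $n$-connected. As $\dim\Gamma_{X'}\le n$, this map lifts to an $n$-connected map $\Gamma_{X'}\to F/G$. All the maps used commute up to homotopy with the projections to $\Gamma_\CY/G$.
\end{proof}

\section{Alterations}

To apply Proposition~\ref{prop:quotient} we must present $\Gamma_X$ as a quotient $\Gamma_Y/G$ in a suitable way. Throughout this section $X$ is semistable.

\begin{defn}
A {\em Galois alteration} of $X$ consists of a semistable model $\CY$, a finite group $G$ acting faithfully on it over $\OO$, and a $G$-invariant surjection $Y\to X$ such that $K(Y)^G$ is finite and purely inseparable over $K(X)$.
\end{defn}

\begin{thm}[de Jong, Gabber; \cite{dJ}, \cite{Vi}, 4.4.1]\label{thm:dJ}
After a finite extension of $K$, any finite collection of projective alterations of $X$ is dominated by a Galois alteration.
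\end{thm}

In the cited statements the group also acts on the extension of $K$; we keep the subgroup that acts trivially on it.

\begin{lemma}\label{lemma:invariants}
For a Galois alteration, $\Gamma_\CY/G\to\Gamma_X$ is a homotopy equivalence.
\end{lemma}
\begin{proof}
Over a dense open $U\subset X$, the map $Y_U/G\to U$ is finite, radicial and surjective. So $Y_U^{\an}/G\to U^{\an}$ is a homeomorphism. By Theorem~\ref{thm:berkovich}, its source deformation retracts onto $\Gamma_\CY/G$ and its target onto $\Gamma_X$.
\end{proof}

\begin{lemma}\label{lemma:kill}
Let $M$ be a finite abelian group and $j>0$. Every class in $H^j(\Gamma_X,M)$ vanishes on some Galois alteration. Every finite covering space of $\Gamma_X$ splits on some Galois alteration.
\end{lemma}
\begin{proof}
A finite covering space of $X^{\an}$ is a finite \'etale analytic cover, and is algebraic by GAGA. With Theorem~\ref{thm:dJ}, this proves the second assertion.

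For the first, let $Y$ run over the normalizations of $X_{\overline K}$ in the finite subextensions of an algebraic closure of its function field. Let $X^+$ be their limit. The local rings of $X^+$ are strictly henselian with algebraically closed residue fields. Its \'etale cohomology is therefore its Zariski cohomology, and since $X^+$ is irreducible,
$$\varinjlim H^j_{\et}(Y,M)=H^j_{\et}(X^+,M)=0.$$

Let $\nu$ be the projection from the \'etale site of $Y^{\an}$ to the underlying space $|Y^{\an}|$. By the comparison theorem for proper schemes (\cite{B1}, \S7.1), there is a spectral sequence
$$E_2^{a,b}=H^a(|Y^{\an}|,R^b\nu_*M)\Rightarrow H^{a+b}_{\et}(Y,M).$$
The stalk of $R^b\nu_*M$ at $y$ is the Galois cohomology $H^b(\mathcal H(y),M)$ of the completed residue field (\cite{B1}, 4.2.4). The spaces $|Y^{\an}|$ are compact Hausdorff, so $\varinjlim E_2^{a,b}$ is the cohomology of a sheaf on $\varprojlim|Y^{\an}|$. Its stalk at $(y_Y)$ is $\varinjlim H^b(\mathcal H(y_Y),M)$.

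The residue field of the point of $Y$ below $y_Y$ is dense in $\mathcal H(y_Y)$, and the union of these residue fields is algebraically closed. By Krasner's lemma, each finite separable extension of $\mathcal H(y_Y)$ embeds in a later $\mathcal H(y_{Y'})$. Thus the stalks vanish for $b>0$, and
$$\varinjlim H^j(|Y^{\an}|,M)=\varinjlim H^j_{\et}(Y,M)=0.$$
It remains to dominate a suitable $Y$ by a Galois alteration.
\end{proof}

A space is {\em $\pi$-finite} if it has finitely many components, each with finitely many nonzero homotopy groups, all of them finite.

\begin{lemma}\label{lemma:section}
A fibration over $\Gamma_X$ with nonempty $\pi$-finite fiber acquires a section on some Galois alteration.
\end{lemma}
\begin{proof}
We climb the Moore--Postnikov tower, replacing $X$ by an alteration at each stage. By the second part of Lemma~\ref{lemma:kill} we may assume that the fiber is connected, and that the outer monodromy action on its fundamental group $H$ is trivial. The first stage is then classified by an element of $H^2(\Gamma_X,Z(H))$. We kill this element and obtain a section of the first stage. The obstruction to lifting a section through each later stage lies in a cohomology group of positive degree, with coefficients in a finite local system. We trivialize the local system and kill the class. There are finitely many stages, and the composite alteration is dominated by a Galois alteration of $X$.
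\end{proof}

\begin{prop}\label{prop:trivialize}
Let $D\to\Gamma_X$ be a fibration whose fiber $\Phi$ is connected and $\pi$-finite. There are a Galois alteration $(\CY,G)$ and a fiber homotopy trivialization of the pullback of $D$ to $\Gamma_\CY$, with the following property. If $s:\Gamma_\CY\to D$ is the lift given by a base point of $\Phi$, then $s\circ g$ is homotopic to $s$ over $\Gamma_X$ for every $g\in G$.
\end{prop}
\begin{proof}
We pull back along the maps $Y^{\an}\to X^{\an}\to\Gamma_X$, which are strictly compatible with group actions and with towers of alterations. The space of self-equivalences of $\Phi$ is $\pi$-finite. Apply Lemma~\ref{lemma:section} to the fibration of equivalences from $\Phi$ to the fibers of $D$. We obtain a trivialization on a Galois alteration $(\CY_1,G_1)$, and hence a lift $s_1:Y_1^{\an}\to D$.

For $g\in G_1$, the points $s_1(y)$ and $s_1(gy)$ lie in the same fiber of $D$. The paths joining them in that fiber form a fibration over $Y_1^{\an}$. Its fiber is $\pi$-finite, and is nonempty because $\Phi$ is connected. By Lemma~\ref{lemma:section} and Theorem~\ref{thm:dJ}, all these fibrations have sections on a single Galois alteration $(\CY,G)$ of $X$ that dominates $Y_1$. Since $K(Y_1)$ is normal over $K(X)$, the map $Y\to Y_1$ is equivariant for a homomorphism $G\to G_1$. The pulled back trivialization has the required property.
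\end{proof}

\section{Branched Covers}

This section is purely topological. We convert a trivialization as in Proposition~\ref{prop:trivialize} into an action of a finite group. No compatibility between the homotopies for different elements $g$ will be needed.

Write $\Delta[N]$ for the standard $N$-simplex. For a simplicial set $Z$, let $Z\<N\>$ be the simplicial subset of $\Delta[N]\times Z$ generated by the pairs $(\sigma,z)$ with $\sigma$ nondegenerate. It is a $\Delta$-complex whose $i$-simplices are the pairs consisting of an $i$-dimensional face of $\Delta[N]$ and an element of $Z_i$. Its closed simplices are embedded, and it is finite if each $Z_i$ is finite.

\begin{lemma}\label{lemma:unravel}
The projection $Z\<N\>\to Z$ is $N$-connected.
\end{lemma}
\begin{proof}
Let $Z_{-1}$ be a point. Call $Z$ {\em conical} if there are maps $c:Z_i\to Z_{i+1}$, for $i\ge-1$, with $d_{i+1}c=\mathrm{id}$ and $d_jc=cd_j$ for $j\le i$. A standard simplex is conical: append its last vertex. For any $Z$ and any vertex $z$, let $L_z$ be the simplicial set whose $i$-simplices are the $(i+1)$-simplices of $Z$ with last vertex $z$. It is conical: repeat the last vertex. The complex $Z\<N\>$ is obtained from $Z\<N-1\>$ by attaching a cone on $L_z\<N-1\>$ for each $z\in Z_0$.

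We claim that $Z\<N\>$ is $(N-1)$-connected when $Z$ is conical. For $N=0$ this says that it is nonempty. If the claim holds for $N-1$, then the description by cones shows that $Z\<N-1\>\to Z\<N\>$ is $(N-1)$-connected for every $Z$. When $Z$ is conical this inclusion is also null-homotopic, since the simplices $(\sigma\cup\{N\},cz)$ extend it over a cone. The claim follows.

Consequently $Z\<N\>\to Z\<\infty\>=\bigcup_MZ\<M\>$ is $N$-connected for every $Z$. The projection $Z\<\infty\>\to Z$ is a weak equivalence for standard simplices, as both sides are contractible. The functor $Z\mapsto Z\<\infty\>$ preserves colimits and inclusions, so induction on skeleta shows that the projection is always a weak equivalence.
\end{proof}

We recall three facts about minimal fibrations \cite{May}. Every Kan fibration is fiber homotopy equivalent to a minimal one. A weak equivalence between minimal fibrations over the same base is an isomorphism. A minimal Kan complex that is $\pi$-finite is finite in each degree.

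\begin{prop}\label{prop:cover}
Let a finite group $G_0$ act on a finite connected simplicial set $S$. Let $D\to S/G_0$ be a minimal fibration with connected $\pi$-finite fiber $\Phi$. Suppose its pullback to $S$ has a fiber homotopy trivialization whose associated lift $s:S\to D$ is homotopic over $S/G_0$ to $s\circ g$, for each $g\in G_0$.

Then for every $N$ there are a finite group $G$ surjecting onto $G_0$, a finite $\Delta$-complex $F$ with embedded simplices and an action of $G$, and an $N$-connected equivariant simplicial map $F\to S$, such that $F/G\cong D\<N\>$ over $S/G_0$.
\end{prop}
\begin{proof}
The group $G_0$ acts on $D_S=D\times_{S/G_0}S$ with quotient $D$. By minimality the trivialization is an isomorphism $D_S\cong S\times\Phi$, which need not be equivariant. Let $\Pi\to\Phi$ be a minimal fibration with contractible total space. Its fiber is equivalent to the loop space of $\Phi$, so $\Pi$ is finite in each degree. It surjects onto $\Phi$ because $\Phi$ is connected. Put
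$$E=S\times\Pi,\qquad q:E\to D_S,\qquad F=E\<N\>.$$
Then $q$ is a minimal fibration, and $F\to S$ is $N$-connected by Lemma~\ref{lemma:unravel}.

Consider the pairs $(g,\alpha)$ in which $g\in G_0$ and $\alpha$ is an automorphism of $\Delta[N]\times E$ covering $\mathrm{id}\times g$ on $\Delta[N]\times D_S$. They form a group which acts on $F$. Let $G$ be its image in the finite group $G_0\times\Aut(F)$. The map $F\to S$ is $G$-equivariant.

We show first that each $g\in G_0$ lifts. A vertex of $\Pi$ over the base point gives an inclusion $\iota:S\to E$ which is a weak equivalence. The hypothesis on $s$ says that $gq\iota$ and $q\iota g$ are homotopic maps $S\to D_S$. By homotopy lifting, $gq\iota$ lifts to a map $S\to E$ homotopic to $\iota g$. As $\iota$ is a trivial cofibration, this lift extends to a map $\tilde g:E\to E$ covering $g$. It is a weak equivalence, and hence an isomorphism by minimality.

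Next, let $\sigma$ be an $i$-dimensional face of $\Delta[N]$, and let $e,e'\in\Pi_i$ have the same image in $\Phi$. The map
$$(\sigma,e):\Delta[i]\longrightarrow\Delta[N]\times\Pi$$
is an injection between contractible simplicial sets, so it is a trivial cofibration. The map $e':\Delta[i]\to\Pi$ therefore extends along it to a map $\beta:\Delta[N]\times\Pi\to\Pi$ over $\Phi$. The endomorphism $(\mathrm{pr}_1,\beta)$ of $\Delta[N]\times\Pi$ lies over $\Delta[N]\times\Phi$ and is a weak equivalence, so it is an automorphism. It takes $(\sigma,e)$ to $(\sigma,e')$. Taking products with the identity of $S$, we see that the kernel of $G\to G_0$ is transitive on the simplices of $F$ above any given simplex of $D_S\<N\>$.

Together these two statements give $F/G=D_S\<N\>/G_0=D\<N\>$.
\end{proof}

\section{Homotopy types of dual complexes}

We can now combine the preceding sections.

\begin{thm}\label{thm:main}
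Let $X$ be a semistable variety, $n\ge1$, and $f:\Delta\to\Gamma_X$ a map from a CW complex. Suppose that the homotopy fiber of $f$ is connected and that its homotopy groups are finite in degrees at most $n$. Then there are a semistable variety $X'$ of dimension $n$, a morphism $X'\to X$, and an $n$-connected map
$$\Gamma_{X'}\longrightarrow\Delta$$
whose composite with $f$ is homotopic to the induced map $\Gamma_{X'}\to\Gamma_X$.
\end{thm}
\begin{proof}
Factor $f$ as an $(n+1)$-connected map $\Delta\to D$ followed by a fibration whose fiber has no homotopy above degree $n$. This fiber is connected and $\pi$-finite. Choose a Galois alteration $(\CY,G_0)$ as in Proposition~\ref{prop:trivialize}, and let $S$ be the nerve of the poset of cells of $\Gamma_\CY$. By Lemma~\ref{lemma:invariants}, $S/G_0\to\Gamma_X$ is a homotopy equivalence. We may therefore replace $D$ by an equivalent minimal fibration over $S/G_0$.

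Apply Proposition~\ref{prop:cover} with $N=n+1$. We obtain a group $G$, acting on $\CY$ through $G_0$, and an equivariant $(n+1)$-connected map $F\to S$ with $F/G=D\<n+1\>$. Proposition~\ref{prop:quotient} gives a morphism $X'\to Y/G_0\to X$ and an $n$-connected map $\Gamma_{X'}\to F/G$ over $\Gamma_X$. By Lemma~\ref{lemma:unravel}, the composite $\Gamma_{X'}\to D$ is $n$-connected. Since $\dim\Gamma_{X'}\le n$, it lifts to an $n$-connected map to $\Delta$.
\end{proof}

\begin{defn}
A connected CW complex $\Delta$ is {\em realizable} if for every $m$ it receives an $m$-connected map from the complex of some toroidal model.
\end{defn}

Finite products of realizable complexes are realizable. The following lemma makes the notion concrete.

\begin{lemma}\label{lemma:wedge}
\begin{enumerate}
\item If $\Delta$ is realizable and $n\ge1$, there is a finite $n$-complex $\Gamma_1$ with an $n$-connected map to $\Delta$ and the following property. For arbitrarily large $a$, the wedge of $\Gamma_1$ with $a$ copies of $S^n$ is homotopy equivalent to $\Gamma_X$ for a semistable $X$ of dimension $n$.
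\item Let $n\ge2$, and let $\Gamma\to\Delta$ be an $n$-connected map of finite complexes of dimension at most $n$, with $\Delta$ simply connected. Then $\Gamma$ is homotopy equivalent to the wedge of $\Delta$ with finitely many $n$-spheres.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), choose an $n$-connected map $\Gamma_\CY\to\Delta$, let $\Gamma_1$ be the $n$-skeleton of the complex of $\CY\times\CD^{n+1}$, and use Remark~\ref{rem:spheres}.

For (2), the map has a homotopy section. The kernel of $H_n(\Gamma)\to H_n(\Delta)$ is free and equals $H_{n+1}(\Delta,\Gamma)$. By the relative Hurewicz theorem it has a basis of spherical classes. The section and this basis define a homology isomorphism from the wedge to $\Gamma$, and both spaces are simply connected.
\end{proof}

\begin{cor}\label{cor:fibration}
If $\Delta'$ is realizable and $\Delta\to\Delta'$ has connected homotopy fiber with finite homotopy groups, then $\Delta$ is realizable. This applies in particular to any rational equivalence $\Delta\to\Delta'$ of simply connected complexes of finite type.
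\end{cor}
\begin{proof}
Choose an $n$-connected map $\Gamma_X\to\Delta'$. The homotopy pullback $\Delta\times_{\Delta'}\Gamma_X$ has an $n$-connected map to $\Delta$. Apply Theorem~\ref{thm:main} to its projection to $\Gamma_X$.
\end{proof}

Taking $\Delta'$ to be a point, we see that every connected complex with finite homotopy groups is realizable. The corollary also shows that the class of groups $\pi_1(\Gamma_X)$ is closed under extensions with finite kernel.

\begin{ex}\label{ex:spheres}
A Tate curve has a semistable model whose complex is a circle, on which $-1$ acts by a reflection. The quotient of a product of $d$ such circles by the group of even sign changes is the double of a cube, that is, $S^d$. By Lemma~\ref{lemma:quotient}, the sphere $S^d$ and its symmetric powers $\Sym^rS^d$ are complexes of toroidal models. The connectivity of
$$\Sym^rS^d\longrightarrow\Sym^\infty S^d\simeq K(\ZZ,d)$$
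tends to infinity with $r$, so $K(\ZZ,d)$ is realizable; the equivalence here is the Dold--Thom theorem \cite{DT}. A simply connected complex of finite type whose rational cohomology is a free graded commutative algebra has a rational equivalence to a product of such spaces. It is therefore realizable. This includes all simply connected $H$-spaces of finite type, and the classifying spaces of all connected compact Lie groups.
\end{ex}

\begin{cor}\label{cor:stable}
Let $\Delta$ be a finite $(r-1)$-connected complex, with $r\ge2$, and let $\max(2,\dim\Delta)\le n\le2r-1$. Then the wedge of $\Delta$ with finitely many $n$-spheres is homotopy equivalent to $\Gamma_X$ for a semistable $X$ of dimension $n$.
\end{cor}
\begin{proof}
Let $\Delta'$ be the Postnikov truncation of $\Delta$ in degrees at most $n-1$. Its rational $k$-invariants are decomposable classes of degree at most $n<2r$, so they vanish. Thus $\Delta'$ has free rational cohomology, and it is realizable by Example~\ref{ex:spheres}. Take $\Gamma_1\to\Delta'$ as in Lemma~\ref{lemma:wedge}(1) and lift it to $\Delta$. The lift is bijective on $\pi_i$ for $i<n$. The group $\pi_n(\Delta)$ is finitely generated, so for large $a$ we can map the $a$ additional spheres onto a set of generators. This gives an $n$-connected map $\Gamma_X\to\Delta$, and Lemma~\ref{lemma:wedge}(2) applies.
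\end{proof}

The case $r=2$, $n=3$ covers every simply connected finite $3$-complex. The corollary also applies to the $r$-fold suspension of any nonempty finite complex of dimension less than $r$.

\section{Rational Homotopy}

Corollary~\ref{cor:fibration} requires an actual map, and two spaces of the same rational homotopy type need not admit a rational equivalence in a prescribed direction. Weights remove this difficulty. Recall that a space is {\em formal} if its rational cochain algebra is equivalent to its cohomology. We need the following consequence of the weight zero description of $H^*(\Gamma_X)$.

\begin{lemma}\label{lemma:formal}
If $\Gamma_X$ is simply connected, then it is formal, and so is each of its homotopy retracts.
\end{lemma}
\begin{proof}
We use a general observation. Let $A\to B$ be a map of commutative differential graded algebras with $B$ formal, and suppose that $H^*(A)\to H^*(B)$ has a left inverse which is a map of graded algebras. Then $A\to B\simeq H^*(B)\to H^*(A)$ is an equivalence, so $A$ is formal. This proves the assertion about retracts from that about $\Gamma_X$.

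A semistable model of $X$, with its charts and strata, descends to the local ring at $R\cap\pi\OO$ of a finitely generated subring $R\subset\OO$ containing $\pi$. A divisorial valuation ring dominating this local ring has finitely generated residue field, and base change to it gives a toroidal model with the same complex up to scale. After completing and subdividing we may thus assume, for this proof, that the model is semistable and $k$ is finitely generated.

For $l$ invertible in $k$, the projection from the \'etale site of $X^{\an}$ to its underlying space gives a map of algebras
$$R\Gamma(\Gamma_X,\overline\QQ_l)\longrightarrow R\Gamma_{\et}(X_{\overline K},\overline\QQ_l).$$
The target is formal by Deligne's theorem (\cite{De}, 5.3.7); see the introduction of \cite{PZ} for this formulation. Its cohomology has nonnegative weights, and the map identifies $H^*(\Gamma_X,\overline\QQ_l)$ with the part of weight zero \cite{B3,HK}. A lift of a Frobenius element acts by a ring automorphism, and its generalized eigenspaces split the weight filtration multiplicatively. Projection to weight zero is the required left inverse. Finally, formality descends from $\overline\QQ_l$ to $\QQ$ (\cite{Su}, 12.1).
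\end{proof}

We also use the following result of Shiga and Papadima; see \cite{Man} for a recent treatment of the self-maps on which it rests.

\begin{prop}[\cite{Sh}; \cite{Pap}, 3.1]\label{prop:lift}
Let $\Delta$ be a finite complex and $\Gamma$ a formal simply connected finite complex. Any map $\Delta\to\Gamma_\QQ$ to the rationalization lifts to $\Gamma$ after composition with a suitable self-equivalence of $\Gamma_\QQ$.
\end{prop}

\begin{thm}\label{thm:criterion}
For a simply connected finite complex $\Delta$, the following are equivalent:
\begin{enumerate}
\item $\Delta$ is realizable.
\item For every $n\ge\max(2,\dim\Delta)$, the wedge of $\Delta$ with finitely many $n$-spheres is homotopy equivalent to $\Gamma_X$ for a semistable $X$ of dimension $n$.
\item $\Delta$ is formal, and for every $m$ there is a semistable $X$ with $\Gamma_X$ simply connected such that the rings $H^*(\Delta,\QQ)$ and $H^*(\Gamma_X,\QQ)$ are isomorphic in degrees at most $m$.
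\end{enumerate}
In particular, these conditions depend only on the rational homotopy type of $\Delta$.
\end{thm}
\begin{proof}
Lemma~\ref{lemma:wedge} shows that (1) implies (2). If (2) holds, then $\Delta$ is a retract of a simply connected $\Gamma_X$, so it is formal by Lemma~\ref{lemma:formal}. Taking $n>m$ gives the rest of (3).

Assume (3), and fix $n$. Choose $X$ as in (3) with $m>\max(n,\dim\Delta)$. Then $H^*(\Delta,\QQ)$ is the quotient of $H^*(\Gamma_X,\QQ)$ by the classes of degree greater than $m$. Both spaces are formal, so the quotient map is induced by a map $\Delta\to(\Gamma_X)_\QQ$. By Proposition~\ref{prop:lift}, there is a map $f:\Delta\to\Gamma_X$ which is an isomorphism on rational cohomology in degrees at most $m$. The groups $\pi_i(\Gamma_X,\Delta)$ are finitely generated, and by the rational Whitehead theorem they are finite for $i\le m$. Thus the homotopy fiber of $f$ is connected and has finite homotopy groups in degrees at most $n$. Theorem~\ref{thm:main} gives an $n$-connected map $\Gamma_{X'}\to\Delta$, which proves (1).
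\end{proof}

\begin{ex}
Suppose that $H^*(\Delta,\QQ)$ is a tensor product of algebras on one generator. Then $\Delta$ is formal. The ring is that of a product of odd spheres and of spaces $\Sym^rS^{2d}$, the latter having cohomology $\QQ[x]/(x^{r+1})$. By Example~\ref{ex:spheres}, $\Delta$ satisfies the conditions of the theorem, whatever its torsion. This covers simply connected rational homology spheres, the complex and quaternionic projective spaces, the Cayley plane, and simply connected compact Lie groups.
\end{ex}

\begin{rem}
In residue characteristic zero every variety contains a sch\"on very affine open subset \cite{LQ}. The parameterizing complex that Helm and Katz attach to it is homotopy equivalent to the dual complex of a semistable compactification \cite{HK}, and by Theorem~\ref{thm:berkovich} this homotopy type is a birational invariant. In that setting, Corollary~\ref{cor:stable} and Theorem~\ref{thm:criterion} therefore also describe the homotopy types of parameterized tropical varieties.
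\end{rem}

\end{document}
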